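\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Signatures and Minimal Triangulations of Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lens space $L(p,q)$ is conjectured to have complexity $S-3$, where $S$ is the sum of the partial quotients of $p/q$. Using rho invariants, it is shown that every lens space has complexity $S-O(S^{3/4}\log S)$, and that the conjecture is true whenever all partial quotients other than the first and last are even. In particular, $L(p,1)$ has complexity $p-3$ for all $p\ge4$. Corresponding results follow for prism manifolds.
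\end{abstract}

\maketitle

\section{Introduction}

The complexity $c(M)$ of a closed, irreducible 3--manifold is the least number of tetrahedra needed to build $M$ by pairing faces. Let $p\ge4$ and $0<q<p/2$, and write
$$p/q=[n_1,\dots,n_r],\qquad n_1,n_r\ge2,\qquad S=n_1+\dots+n_r$$
for the regular continued fraction and the sum of its partial quotients. The minimal layered triangulation of $L(p,q)$ has $S-3$ tetrahedra, and Matveev \cite{Mat} and Jaco and Rubinstein \cite{JRL} conjectured that $c(L(p,q))=S-3$. Jaco, Rubinstein and Tillmann proved this for a family containing $L(2k,1)$ in \cite{JRT1}, and for $L(4k,2k-1)$ in \cite{JRT2}. Further cases with $p$ even follow from \cite{JRST,Nak}, and Hobkirk and Spreer \cite{HS} recently settled $L(3k,1)$. These results all use cohomology with coefficients in $\Z_2$ or $\Z_3$. For arbitrary lens spaces, Lackenby and Purcell \cite{LP} showed that the complexity is at least a small universal multiple of $S$.

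The approach taken here needs no small torsion. A triangulation of $M$ with $T$ tetrahedra gives a Heegaard diagram with $T+3$ regions. Four copies of $M$ cobound, with a graph manifold, a 4--manifold which has one 2--handle for each region. Hence second differences of the rho invariant of $M$ are, up to a constant, signatures of Hermitian forms of size $T+3$. On a lens space the rho invariant oscillates strongly along certain arithmetic progressions of characters. Each oscillation forces zeros of a determinant, and counting these gives the conjecture up to a term of lower order.

\begin{theorem}\label{thm:asym}
There is an absolute constant $C$ such that, for every lens space as above,
$$S-C\,S^{3/4}\log S\ \le\ c(L(p,q))\ \le\ S-3 .$$
\end{theorem}

In favourable cases the size of the form already gives the exact answer.

\begin{theorem}\label{thm:exact}
If $n_2,\dots,n_{r-1}$ are even, then $c(L(p,q))=S-3$.
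\end{theorem}

The hypothesis is empty when $r\le2$, so we have:

\begin{corollary}
$c(L(p,1))=p-3$ for all $p\ge4$, and $c(L(kl+1,l))=k+l-3$ for all $k,l\ge2$.
\end{corollary}

Fill the orientable twisted $I$--bundle over the Klein bottle along a slope which meets the fibres of its two Seifert fibrations in $k$ and $l$ points, where $k>l$. The case $l=1$ gives $L(4k,2k-1)$ and $S^3/Q_{4k}$, which have complexity $k$ by \cite{JRT2}. The covering argument of that paper now reaches the other prism manifolds.

\begin{corollary}\label{cor:prism}
Let $P$ be such a filling with $l\ge2$. Write $k/l=[n_1,\dots,n_r]$ with $n_r\ge2$, and $S=\sum n_i$. Then $S-O(S^{3/4}\log S)\le c(P)\le S+1$. If $n_2,\dots,n_{r-1}$ are even, then $c(P)=S+1$.
\end{corollary}

We do not prove the exact conjecture for all lens spaces, and we make no claim about uniqueness of minimal triangulations.

The use of rho invariants to bound complexity is due to Cha \cite{Cha}. Adding the contributions of three classes with sum zero is modelled on \cite{JRT3}, and the chains in Lemma \ref{lem:osc} follow the surfaces of Bredon and Wood \cite{BW}. The form in Lemma \ref{lem:form} is an analogue for Heegaard diagrams of Kashaev's matrix for link diagrams \cite{Kas,CFL}, and it is computed with twisted cycles in the manner of \cite{KY}.

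\section{Heegaard diagrams and signatures}

A \emph{character} of a space $Y$ is a homomorphism $\phi\colon H_1(Y)\to\R/\Z$. Write $e(x)=\exp(2\pi ix)$, and $\|x\|$ for the distance from $x$ to $\Z$. Twisted homology has coefficients in the flat line bundle $e(\phi)$, and \emph{acyclic} means that it vanishes. We use the following properties of the rho invariant of a closed oriented 3--manifold \cite{APS,FL}. It vanishes on the zero character, is additive over components, and changes sign with the orientation. It is constant along a path of acyclic characters. Finally,
\begin{equation}\label{eq:aps}
\rho(\partial W,\phi)=\sign_\phi W-\sign W
\end{equation}
for every character $\phi$ of a compact oriented 4--manifold $W$.

\begin{lemma}\label{lem:plumb}
Let $X$ be a plumbing of spheres and $\chi$ a character of the complement of the spheres. Call a sphere \emph{live} if $\chi$ is non-zero on its meridian, and let $X'$ be a small regular neighbourhood of the live spheres. Then $\partial X'$ is acyclic, and
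$$\rho(\partial X,\chi)+\sign X=\rho(\partial X',\chi)+\sign X'+\sigma,$$
where $\sigma$ is the twisted signature of the span of the spheres disjoint from $X'$.
\end{lemma}

\begin{proof}
The manifold $\partial X'$ is a union of circle bundles with non-trivial holonomy along the fibres, glued along tori containing these fibres. So it is acyclic. The character extends over $X''=\overline{X\setminus X'}$, which retracts to the union of $\partial X'$ and the remaining spheres, punctured where they meet $X'$. A class in $H_2(X'';\chi)=H_2(X'',\partial X';\chi)$ is a flat section over each of these spheres, and it must vanish on any sphere which has a puncture. Apply \eqref{eq:aps} and Novikov additivity.
\end{proof}

Let $M=U\cup_\Sigma U'$ be a Heegaard splitting. A \emph{diagram} consists of $\alpha$--curves, bounding disjoint discs which cut $U$ into balls, and $\beta$--curves, doing the same for $U'$. We require that the \emph{regions}, the components of the complement of all the curves in $\Sigma$, are discs. Let $\RR$ be the set of regions and $\nu$ the total number of balls.

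Let $s,a,b$ be characters of $M$. Choose \emph{weights} $\theta_\alpha\in\R/\Z$ on the co-oriented $\alpha$--discs so that intersection with the weighted discs gives $b|_U$. Likewise choose weights $\theta_\beta$ giving $a|_{U'}$.

Use coordinates $(t,t')$ on $[-1,1]^2$. Form $W$ from $\Sigma\times[-1,1]^2$ by attaching a copy of $U\times[-1,1]$ along each side $t'=\pm1$ and a copy of $U'\times[-1,1]$ along each side $t=\pm1$. Its boundary consists of four copies $M_{ii'}$ of $M$, with orientations $(-1)^{i+i'}$. Here $i=0$ on $t<0$ and $i=1$ on $t>0$, and $i'$ refers similarly to $t'$. In the slice $t=0$, each $\alpha$--disc doubles to a sphere $A_\alpha$. In the slice $t'=0$, each $\beta$--disc doubles to a sphere $B_\beta$. These spheres have trivial normal bundles and meet at the crossings of the diagram. Let $X$ be their regular neighbourhood and $W_0=\overline{W\setminus X}$.

The weighted $\alpha$--discs extend, by a chain in $U'$, to a 2--cycle dual to $b$. Its preimage in the half $t\ge0$ of $W$ is a relative 3--chain with boundary $\pm\sum\theta_\alpha A_\alpha$, and so defines a character of $W_0$. Do the same for $a$, and add to these two characters the pull-back of $s$. The sum $\chi$ restricts to $\phi_{ii'}=s+ib+i'a$ on $M_{ii'}$, and its values on the meridians of the spheres are the weights, up to sign.

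Away from the cross $tt'=0$, the manifold $W_0$ is a collar on the four $M_{ii'}$. Over each arm of the cross it is a thickening of the balls of $U$ or $U'$, and over the centre it is a thickening of the regions. So $W_0$ is obtained from the collar by attaching $2\nu$ 1--handles and one 2--handle for each region. Dually, the twisted chain complex of $(W_0,\partial X)$ is
$$\partial\colon\C^{2\nu}\to\C^{\RR}$$
in degrees three and two, and that of $(W_0,\bigcup M_{ii'})$ is its adjoint.

\begin{proposition}\label{pro:four}
There is a number $\gamma$, independent of $s$, such that
$$\rho(s+a+b)-\rho(s+a)-\rho(s+b)+\rho(s)=\sign_\chi W_0+\gamma .$$
Moreover, $|\sign_\chi W_0|\le|\RR|-\rk\partial$.
\end{proposition}

\begin{proof}
By \eqref{eq:aps}, we must show that $\rho(\partial X,\chi)$ does not depend on $s$. In Lemma \ref{lem:plumb} we have $\sigma=0$, because the $A_\alpha$ span an isotropic subspace and so do the $B_\beta$. Since $\pi_1(X)$ is free, $s|_X$ can be deformed to zero. During this deformation $\partial X'$ stays acyclic, so its rho invariant is constant. The inequality holds because the intersection form factors through $H_2(W_0,\partial X;\chi)=\C^\RR/\im\partial$.
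\end{proof}

From now on $M=L(p,q)$ and $H=H_1(M)$. Fix a minimal triangulation, with $T\le S-3$ tetrahedra. It has one vertex \cite[Theorem 6.1]{JR0}, and hence $T+1$ edges. A spanning tree of the dual graph determines a diagram as follows. Let $U$ be a neighbourhood of the 1--skeleton, with one $\alpha$--curve for each edge. Take one $\beta$--curve for each of the $T+1$ faces not dual to the tree. The regions are corners of tetrahedra glued along a forest, so they are discs. Each $\beta$--curve has three crossings, and an Euler characteristic count gives
\begin{equation}\label{eq:regions}
\nu=2,\qquad |\RR|=T+3 .
\end{equation}

\section{Rho invariants of lens spaces}

A \emph{chain} is a sequence $u_0,\dots,u_{m+1}$ in the first homology of the Heegaard torus such that $u_i\cdot u_{i+1}=1$ and $u_0,u_{m+1}$ are the two meridians, up to sign. Write $u_{i-1}+u_{i+1}=c_iu_i$. Then $\pm M$ bounds the linear plumbing whose matrix $\Lambda$ has diagonal $c_1,\dots,c_m$ and adjacent entries $-1$. A character $\phi$ is identified with the vector $x=(\phi(u_i))\in(\R/\Z)^m$, and the characters are the solutions of $\Lambda x=0$. For any $x\in(\R/\Z)^m$, put
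$$\Phi(x)=2\,\xi^t\Lambda\xi,\qquad\text{where }\xi_i\in[-\tfrac12,\tfrac12]\text{ and }\xi_i\equiv x_i-\tfrac12 .$$
For every non-zero character we have, with a sign depending only on orientations,
\begin{equation}\label{eq:rho}
\pm\rho(x)=\tfrac12\operatorname{tr}\Lambda-\sign\Lambda-\Phi(x).
\end{equation}
When no $x_i$ vanishes, this is the surgery formula of Casson--Gordon type \cite[Theorem 6.7]{CF}, \cite[Theorem 4.24]{Tof} applied to a chain of unknots, whose multivariable signature is zero. If $x_i=0$, then $1<i<m$ and $x_{i-1}=-x_{i+1}\ne0$. So the terms involving $\xi_i$ cancel $c_i/2$, for either choice of $\xi_i$, and \eqref{eq:rho} follows by Lemma \ref{lem:plumb}.

The \emph{standard chain} has $m=r$ and $c_i=(-1)^{i+1}n_i$. For this chain let $g_i\in\R^r$ be the $i$th column of $\Lambda^{-1}$. Modulo $\Z^r$ it is a character, and each of $g_1,g_r$ generates the character group. If $k_{i,j}$ denotes the numerator of $[n_i,\dots,n_j]$, equal to $1$ for the empty fraction, then
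\begin{equation}\label{eq:inv}
|(\Lambda^{-1})_{ij}|=k_{1,i-1}\,k_{j+1,r}/p\ \le\ 1/k_{i,j}\qquad(i\le j).
\end{equation}

\begin{lemma}\label{lem:lip}
For any chain, let $J$ be a set of indices containing $1$ and $m$. Suppose that $x\in(\R/\Z)^m$ and $\epsilon\in\R^m$ satisfy $(\Lambda x)_i=0$ and $(\Lambda\epsilon)_i=0$ for $i\notin J$, and that neither $x$ nor $x+\epsilon$ has two consecutive zero coordinates. Then
$$\Phi(x+\epsilon)-\Phi(x)=O\Big(\sum_{i\in J}\big(1+|\epsilon_i|+|(\Lambda\epsilon)_i|\big)\Big).$$
\end{lemma}

\begin{proof}
Two consecutive coordinates of a solution of the equations indexed by $i\notin J$ can be prescribed freely. So after translating the segment from $x$ to $x+\epsilon$ by a small generic solution, it contains no point with two consecutive zeros. Along it, $\Phi$ has derivative $4\xi^t\Lambda\epsilon$, and it jumps by $\pm4(\xi_{i-1}+\xi_{i+1})$ when $x_i$ passes zero. This jump vanishes for $i\notin J$. For $i\in J$ it is at most $4$, and it occurs $O(1+|\epsilon_i|)$ times, including during the translation.
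\end{proof}

The entries in \eqref{eq:inv} decay exponentially in $j-i$. Hence for non-zero characters $\phi,\phi'$ and integers $v_i$,
\begin{equation}\label{eq:lip}
\phi'-\phi=\textstyle\sum v_ig_i\quad\Longrightarrow\quad\rho(\phi')-\rho(\phi)=O\big(1+\sum|v_i|\big).
\end{equation}

\begin{lemma}\label{lem:osc}
There are characters $a_1+a_2+a_3=0$ and non-negative integers $A_1+A_2+A_3=S-1$ with the following property. If $(a,A)$ is one of the pairs $(a_k,A_k)$ and $A\ge2$, then there are a character $s$, a number $\gamma$ and a sign such that
$$\rho(\phi)=\gamma\pm(-1)^jA/2+O\big(1+|j|+\textstyle\sum|v_i|\big)$$
for every non-zero character $\phi=s+ja+\sum v_ig_i$.
\end{lemma}

\begin{proof}
The geodesic between the two meridians $\mu_1,\mu_2$ crosses $S$ Farey triangles. Let $\psi_1,\psi_2$ be the real linear functionals dual to $\mu_1,\mu_2$. They are bounded by $1$ on the vertices of these triangles, and they induce the characters $\pm g_1,\pm g_r$.

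Let $h$ be one of the three characters of order two of the Heegaard torus. Put $a=h-\eta_1\psi_1-\eta_2\psi_2$, where $\eta_i\in\{0,\pm\frac12\}$ lifts $h(\mu_i)$. This is a character of $M$. The lifts can be chosen so that the three characters $a$ have sum zero.

Each Farey triangle has exactly one vertex in $\ker h$. Let $w_0,\dots,w_A$ be the distinct such vertices, in order. On passing from one triangle to the next, this vertex changes for exactly one of the three $h$. So the three numbers $A$ have sum $S-1$.

Choose signs so that $w_j\cdot w_{j+1}=2$. Then $w'_j=(w_j+w_{j+1})/2$ is a vertex of the triangles, and $h(w_j')=\frac12$. The sequence $w_0,w_0',w_1,\dots,w_A$, extended by the meridians where necessary, is a chain with coefficient $2$ at each $w'_j$. Also $w_{j-1}+w_{j+1}=d_jw_j$ with $d_j$ even and non-zero.

Put $\kappa_j=1$ if $4\mid d_j$, and $\kappa_j=0$ otherwise. By Brouwer's theorem, the system
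$$\zeta_j=(\zeta_{j-1}+\zeta_{j+1}+\kappa_j)/d_j\quad(0<j<A),\qquad\zeta_0=\zeta_A=0,$$
has a solution with all $|\zeta_j|\le\frac12$. Equality at one index would propagate to $\zeta_0$, so $z_j=\frac12+\zeta_j$ lies in $(0,1)$. Since $z_{j-1}+z_{j+1}-d_jz_j\in2\Z$, the values $x(w_j)=z_j$ and $x(w_j')=(z_j+z_{j+1})/2$ define a non-zero character $x$ of the torus.

The terms of $\Phi$ involving $w_j'$ are $4(\xi(w'_j)-\bar\xi)^2-4\bar\xi^2$, where $\bar\xi=(\zeta_j+\zeta_{j+1})/2$. The first of these equals $0$ at $x$ and $1$ at $x+h$. Allowing for the ends of the chain, we get $\Phi(x+h)-\Phi(x)=A+O(1)$.

Subtract multiples of $\psi_1,\psi_2$, with coefficients at most $\frac12$ in modulus, from $x$ to obtain a character $s$ of $M$. Then $s+ja$ and $s+ja+g_1$ differ from $x+jh$ by combinations of $\psi_1,\psi_2$ with coefficients $O(1+|j|)$. At least one of the two is non-zero, and for it the claim follows from \eqref{eq:rho} and Lemma \ref{lem:lip} with $J=\{1,m\}$. Now apply \eqref{eq:lip}.
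\end{proof}

\section{Minimal layered triangulations}

In this section we use the diagram in \eqref{eq:regions} and take $b=-a$. Each region determines a path from the centre of the ball of $U'$ to that of $U$. Comparing it with a fixed such path gives a \emph{label} $z\in H$. Let $Z\subset H$ be the set of labels. Crossing an $\alpha$--curve changes the label by the class of the corresponding edge.

The 2--handle of a region is attached along the four 1--handles and the four copies of its path, which are traversed in alternating directions. The successive holonomies along this loop are $s$, $-b$, $s+a$ and $0$, evaluated on the label, up to constants independent of the region. So $\rk\partial$ is the dimension $\rk(s)$ of the span of $1$, $e(a)$, $e(s)$ and $e(s+a)$ as functions on $Z$. With $D(s)=\rho(s+a)+\rho(s-a)-2\rho(s)$, Proposition \ref{pro:four} gives
\begin{equation}\label{eq:main}
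|D(s)-D(s')|\le2T+6-\rk(s)-\rk(s').
\end{equation}

\begin{lemma}\label{lem:rank}
Up to three distinct characters always give linearly independent functions on $Z$. If $2a$, $2s$ and $s\pm a$ are non-zero, and one of $\ker a$, $\ker s$ contains the other, then $\rk(s)=4$.
\end{lemma}

\begin{proof}
We start with two observations about a character $\phi$.

(i) \emph{If $\phi|_Z$ has a real lift $f$ such that $f(z')-f(z)$ depends only on $z'-z$, then $\phi=0$.} Indeed, the jumps of $f$ across the $\alpha$--curves assign real numbers to the edges, and these sum to zero along each $\beta$--curve. So $\phi$ lifts to a homomorphism $H\to\R$.

(ii) \emph{If $\phi$ takes at most two values on $Z$, then $2\phi=0$.} If the values differ by $\frac12$, apply (i) to $2\phi$. Otherwise apply (i) to $\phi$.

By (i), two distinct characters are independent. Suppose that three satisfy a relation, necessarily with non-zero coefficients. Two non-concentric circles meet in at most two points, so the differences of the three characters take at most two values on $Z$. By (ii) they all have order two, which is impossible because $H$ is cyclic.

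Now suppose $c_0+c_1x+c_2y+c_3xy=0$ on $Z$, where $x=e(a)$ and $y=e(s)$. If $c_0c_3=c_1c_2$, the relation factorises, so there are constants $x_0,y_0$ such that $x=x_0$ or $y=y_0$ at each point of $Z$. If $\ker a\subset\ker s$, then $s$ takes at most two values, contrary to (ii). The other inclusion is symmetric.

If $c_0c_3\ne c_1c_2$, then $y$ is a M\"obius function of $x$. By (ii), $x$ takes at least three values, so this function preserves the unit circle. Let $\mu\colon\R\to\R$ lift it, and let $\pm1$ be its degree. Then $f(z)=\mu(a(z))\mp a(z)$ is a well-defined real lift of $s\mp a$. If $d\in[0,1)$ represents $a(z'-z)$, then $\pm(\mu(a(z)+d)-\mu(a(z)))$ is the representative of $\pm s(z'-z)$ in $[0,1)$. So (i) gives $s\mp a=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Suppose first that $r=1$. By \eqref{eq:rho}, $\pm\rho(jg_1)=2j(p-j)/p-1$ for $0<j<p$. Take $a=\lfloor p/2\rfloor g_1$, so that $D(0)-D(a)=4\rho(a)-\rho(2a)$. If $p$ is even, this has modulus $2p-4$, and $\rk(0)=\rk(a)=2$. If $p$ is odd, it has modulus $2p-5$, and $\rk(0)=2$, $\rk(a)=3$. In both cases \eqref{eq:main} gives $T\ge p-3$.

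Now let $r\ge2$. The case where $n_1$ and $n_r$ are both odd is known. Here the least genus of a non-orientable surface in $M$ is $g=S/2$ by \cite{BW}, and $T\ge2g-3$ by \cite{JRT1}, see also \cite[Theorem 1]{JRST}. The case $[2,2]$ is trivial. Reversing the continued fraction does not change $M$, so we may assume that $n_1\le n_r$. Then $k_{2,r}\ge3$.

Use the standard chain. Let $h_o$ be the vector with entries $0$ in the odd places and $\frac12$ in the even places, and let $h_e$ be the opposite pattern. Choose $\kappa=\pm1$ so that the first entries of $g_1$ and $\kappa g_r$ have opposite signs. As the interior $n_i$ are even, each of $h_o+h_e$, $h_o$, $h_e$ becomes a character after adding $t_1g_1+t_2\kappa g_r$ for suitable $t_1,t_2\in\{0,\frac12\}$. Call these characters $a$, $s$, $s'$ respectively.

Each of $s$, $s\pm a$, $s'$, $s'\pm a$ then has the form $y+\epsilon$, with $y\in\{h_o,h_e\}$ and $\epsilon=t_1g_1+t_2\kappa g_r$. Either both $t_i$ lie in $[0,1]$, or both lie in $[-\frac12,\frac12]$. If $y$ vanishes at an end of the chain, the corresponding $t_i$ is $\pm\frac12$. By \eqref{eq:inv},
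$$|\epsilon_j|\le(|t_1|k_{j+1,r}+|t_2|k_{1,j-1})/p .$$
For $1<j<r$ this is at most $\frac12$, since $p\ge2k_{1,j-1}k_{j+1,r}$ and both factors are at least $2$. At $j=r$ it is at most $1$, and at most $\frac12$ if $y_r=\frac12$. Here we use $p\ge2k_{1,r-1}+k_{1,r-2}$, and that $|t_1|=\frac12$ when $r=2$ and $y_r=\frac12$. At $j=1$, the choice of $\kappa$ gives $|\epsilon_1|<\frac12$. If $y_1=0$, then $\epsilon_1\ne0$ because $k_{2,r}\ge3$.

So all six characters are non-zero. Moreover $\xi=\epsilon-\sigma/2$, where $\sigma_j=\pm1$ if $y_j=0$ and $\sigma_j=0$ otherwise. Therefore
$$\Phi(y+\epsilon)=2\epsilon^t\Lambda\epsilon+\tfrac12\sum_{y_j=0}c_j-2\sigma^t\Lambda\epsilon .$$
The first term makes the same contribution to $D(s)$ and $D(s')$. The second is larger by $S/2$ for $h_o$ than for $h_e$. The third contributes $\pm1$ for each end at which $y$ vanishes. Hence
$$|D(s)-D(s')|\ge2S-8 .$$

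We check that $\rk(s)=4$. If exactly one of $n_1,n_r$ is even, then $2a$ is $g_1$ or $\pm g_r$. If both are even, then $2a=g_1+\kappa g_r\ne0$, and if in addition $r$ is even, then $2s=g_1$. In these cases $p$ is odd and one of $a,s$ is injective. If both are even and $r$ is odd, then $s-a=h_e$ has order two. So $2s=2a\ne0$, and the kernels of $s$ and $a$ in the cyclic group $H$ are nested. In every case Lemma \ref{lem:rank} applies. It also gives $\rk(s')\ge3$. Now \eqref{eq:main} reads $2S-8\le2T-1$, whence $T\ge S-3$.
\end{proof}

\section{The general lower bound}

Throughout this section $S$ is large and $K=\lceil S^{1/4}\rceil$. Put $N=K^3$ and $\delta=\frac12\,4^{-K^2}$. All implied constants are absolute.

\subsection{The intersection form}

For $\theta\ne0$ in $\R/\Z$, define a Hermitian form on $\C^2$ by
$$C_\theta(y_0,y_1)=\cot(\pi\theta)\,|y_1-y_0|^2+2\operatorname{Im}(\bar y_1y_0).$$
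Regard $\C^\RR$ as the space of $s$--flat sections over the regions. At each crossing choose oriented coordinates in which the two curves are the axes, and co-orient the curves accordingly. The values of a section at the four corners form an element of $\C^2\otimes\C^2$, the first factor being transverse to $\alpha$. If all weights are non-zero, put
\begin{equation}\label{eq:Q}
Q=\sum_{\text{crossings}}C_{\theta_\alpha}\otimes C_{\theta_\beta}.
\end{equation}
Since $C_{-\theta}(y_1,y_0)=-C_\theta(y_0,y_1)$, the choice of coordinates is immaterial. The formula makes sense for arbitrary non-zero weights, even if they vary from crossing to crossing.

\begin{lemma}\label{lem:form}
If the weights come from characters $a,b$ and are non-zero, then the intersection form of $W_0$, pulled back to $\C^\RR$, is $\pm Q/4$.
\end{lemma}

\begin{proof}
As $\partial X$ is acyclic, we may compute with locally finite cycles in the complement of the spheres. Near a crossing this complement is $\C^*\times\C^*$, and the regions are the quadrants of $\R^*\times\R^*$.

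Consider one factor. A pair $(y_0,y_1)$ is a chain carried by the two real half-lines. Pushed into the lower half-plane, it acquires a vertical segment ending at the puncture, with coefficient $y_1-y_0$. A second pair $y'$, pushed into the upper half-plane, acquires such a segment with coefficient $y_1'-\omega y_0'$. Here $\omega=e(\theta)$, which fixes our sign convention for weights. Replace the end of one segment by a small circle with coefficient divided by $1-\omega$. The intersection number is then, up to a fixed sign,
\begin{equation}\label{eq:I}
I_\theta(y,y')=\frac{\overline{(y_1-y_0)}\,(y_1'-\omega y_0')}{1-\omega}=\frac i2\,C_\theta(y,y')+\frac12\,(\bar y_1y_1'-\bar y_0y_0').
\end{equation}

Now push one 2--cycle to $t=t'=-\frac12$ and the other to $t=t'=\frac12$. Their closures meet only at the crossings, where both are sums of products of the above chains. So the form is $\pm\sum I_{\theta_\alpha}\otimes I_{\theta_\beta}$. All products involving the last term of \eqref{eq:I} telescope along the curves.
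\end{proof}

We need one identity. The form
\begin{equation}\label{eq:tri}
C_{\theta_1}(y_0,y_1)+C_{\theta_2}(y_1,y_2)+C_{\theta_3}(y_2,y_0)
\end{equation}
depends only on $y_1-y_0$ and $y_2-y_1$, so it has rank at most two. In these variables its determinant is $\sum_{i<j}\cot\pi\theta_i\cot\pi\theta_j-1$. Hence it has rank one if $\theta_1+\theta_2+\theta_3=0$. Equivalently, if $\theta_1+\theta_2\ne0$, there is a linear form $\ell$ such that
\begin{equation}\label{eq:merge}
C_{\theta_1}(y_0,y_1)+C_{\theta_2}(y_1,y_2)=C_{\theta_1+\theta_2}(y_0,y_2)+(\cot\pi\theta_1+\cot\pi\theta_2)\,|y_1-\ell(y_0,y_2)|^2 .
\end{equation}

\begin{lemma}\label{lem:small}
In Lemma \ref{lem:form}, suppose that there are $O(S)$ crossings, that all weights satisfy $\|\theta\|\ge S^{-3}$, and that the four $\phi_{ii'}$ are non-zero. Suppose also that all but three balls lie between pairs of parallel $\alpha$--discs. Then $\ker Q=\im\partial$, and $Q$ has $O(K^2\log K)$ non-zero eigenvalues of modulus at most $4\delta$.
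\end{lemma}

\begin{proof}
At a crossing, split each factor $\C^2$ into the lines $E_0=\C(1,1)$ and $E_1=\C(1,e(\theta))$. The projections have norm $S^{O(1)}$, and $E_i\otimes E_{i'}$ is the fibre of the bundle $e(\phi_{ii'})$. The boundaries of the two 3--handles of a ball of $U$ are sections of modulus one on the regions of that ball. At every crossing they lie in $\C^2\otimes E_0$ and $\C^2\otimes E_1$ respectively. The description for $U'$ is symmetric.

Write $\partial\zeta=v+w$, where $v$ comes from $U$ and $w$ from $U'$. Let $v_{ii'}$ and $w_{ii'}$ be their components in $E_i\otimes E_{i'}$. Then $v_{ii'}$ is $\phi_{ii'}$--flat along the $\alpha$--curves, $w_{ii'}$ is $\phi_{ii'}$--flat along the $\beta$--curves, and $|v_{ii'}+w_{ii'}|\le S^{O(1)}|\partial\zeta|$ at each crossing. The union of the curves is connected and carries $H$, so it contains an embedded cycle whose holonomy is a non-trivial $p$th root of unity. Following this cycle, and then the whole graph, bounds all the components by $p\,S^{O(1)}|\partial\zeta|$. Hence $|\zeta|\le p\,S^{O(1)}|\partial\zeta|$.

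If $\zeta$ involves only the balls between parallel discs, then $|\zeta|\le S^{O(1)}|\partial\zeta|$. Indeed, these balls have disjoint sets of regions, and the ratio of the two sections of each changes by $e(\theta_\beta)$ across a $\beta$--curve. Thus all but six singular values of $\partial$ are at least $S^{-O(1)}$. Since $p\le2^S$, we obtain $|\log\det\partial^*\partial|=O(S\log S)$.

All components of $\partial W_0$ are acyclic, so the intersection form is non-degenerate and $\ker Q=\im\partial$. The homology groups of $(W_0,\partial X)$ and $(W_0,\bigcup M_{ii'})$ are both identified with $(\im\partial)^\perp$, and the isomorphism between them through $H_2(W_0)$ is $\pm Q/4$. Apply multiplicativity of Reidemeister torsion \cite{Mil} to these two pairs. It expresses the modulus of the determinant of this isomorphism as a product of $\det\partial^*\partial$ and the moduli of the torsions of $\partial X$ and the $M_{ii'}$, each with exponent $\pm1$.

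The torsion of $\partial X$ is the product over the curves of $(1-e(\theta))^{\pm(d-2)}$, where $d$ is the number of crossings on the curve. That of $M_{ii'}$ is $((1-\omega)(1-\omega'))^{\pm1}$ for non-trivial $p$th roots of unity $\omega,\omega'$. So the product of the non-zero eigenvalues of $Q$ has modulus at least $S^{-O(S)}$. There are $O(S)$ eigenvalues, each of modulus at most $S^{O(1)}$. Hence $O(S\log S/K^2)$ of the non-zero ones have modulus at most $4\delta$.
\end{proof}

\subsection{Moving a character away from zero}

\begin{lemma}\label{lem:b}
Given a character $a$ and a list of at most $S$ non-zero elements $h\in H$, there is a character $b=a+\sum v_ig_i$ with $\sum|v_i|=O(K^3)$ such that $\|b(h)\|\ge\delta$ for all but $O(K^3\log K)$ members of the list.
\end{lemma}

\begin{proof}
Put $g_0=g_{r+1}=0$ and $\mu_i(h)=\max(\|g_i(h)\|,\|g_{i+1}(h)\|)$. The vector $(g_i(h))$ satisfies $\Lambda y=0$ modulo $1$. So $\mu_i\le(n_i+1)\mu_{i-1}$. Also, if all $\mu_i(h)<1/(S+2)$, then the small real representatives satisfy $\Lambda y=0$, and hence $h=0$.

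Let $0=i_0<i_1<\cdots$ be the indices at which $\lfloor(n_1+\dots+n_i)/K^2\rfloor$ takes a new value, and let $J$ consist of all $i_k$ and $i_k+1$. Then $|J|=O(K^2)$. From $i_k$ up to and including the next such index, or up to $r$, we have $\mu_i\le(S+1)2^{K^2}\mu_{i_k}$.

We claim that if $h$ has order greater than $K$, then some $i\in J$ satisfies $\|m\,g_i(h)\|\ge2\delta$ for all $1\le m\le K$. Otherwise each $g_i(h)$, $i\in J$, is within $2\delta$ of a fraction with denominator at most $K$. Choose $m\le K$ with $\mu_0(mh)\le2K\delta$. If $\mu_{i_k}(mh)\le2K\delta$, then $\mu_i(mh)<1/(S+2)$ up to and including $i_{k+1}$. For $i\in J$, the value $g_i(mh)$ is within $2K\delta$ of a fraction with denominator at most $K$. For $i=i_{k+1}$ and $i_{k+1}+1$ this fraction must therefore be zero, so $\mu_{i_{k+1}}(mh)\le2K\delta$. By induction $mh=0$, which proves the claim.

Let $b=a+mg_1+\sum_{i\in J}m_ig_i$, with independent uniform coefficients $m\in\{1,\dots,K^3\}$ and $m_i\in\{1,\dots,K\}$. By the claim, $\|b(h)\|<\delta$ has probability at most $1/K$ when $h$ has order greater than $K$.

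Write $b=(n+m)g_1$, where the integer $n$ is determined by the $m_i$. By the linear sieve \cite[Chapter 8]{HR}, any $K^3$ consecutive integers include $\gg K^3/\log K$ with no prime factor at most $K$. So $n+m$ is such an integer with probability $\gg1/\log K$. In that event $\|b(h)\|\ge1/K$ for every non-zero $h$ of order at most $K$. Conditional on it, the expected number of exceptions is $O(S\log K/K)$.
\end{proof}

\subsection{Counting zeros}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Call a face \emph{null} if its three edges vanish in $H$. Choose the spanning tree of the dual graph to contain a maximal forest of the subgraph dual to the null faces. For each of the $T+1$ faces $f$ not dual to the tree, let $y_f\in H$ be the class of the dual loop that it determines. If $f$ is null, this loop crosses only null faces. Two faces of a tetrahedron share an edge, so the loop is homotopic into the union of the null faces, and $y_f=0$.

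We shall show that each pair $(a,A)$ of Lemma \ref{lem:osc} satisfies
\begin{equation}\label{eq:goal}
A\le\sum_f\|a(y_f)\|+O(K^3\log K).
\end{equation}
Three elements of $\R/\Z$ with sum zero have norms adding up to at most $1$. So adding the three inequalities gives $S-1\le T+1+O(K^3\log K)$, which is the theorem. We may assume that $A\ge2$.

\smallskip
\emph{Step 1: the characters.} Select an edge which is non-zero in $H$ from each face $f$ that is not null, and apply Lemma \ref{lem:b} to obtain $b$. Call $f$ \emph{good} if its selected edge $h$ has $\|b(h)\|\ge\delta$. Take $s$ from Lemma \ref{lem:osc}. Since $p\ge S$, we can add to it a multiple $mg_1$, with $m=O(N)$, so that $s+ja$ and $s+b+ja$ are non-zero for $|j|\le N+1$. Put $s'=s+a$. For $|j|\le N$, Lemma \ref{lem:osc} gives
\begin{equation}\label{eq:alt}
\big(\rho(s+b+ja)-\rho(s+ja)\big)-\big(\rho(s'+b+ja)-\rho(s'+ja)\big)=\pm2(-1)^jA+O(K^3).
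\end{equation}

\smallskip
\emph{Step 2: the diagram.} Start with the diagram determined by the tree, and co-orient its $\beta$--discs. On the boundary of the ball of $U'$, the $\alpha$--arcs join the two sides of these discs into a connected trivalent graph. Take the boundary of a neighbourhood of a spanning tree of this graph, and push it across each negative side. The resulting curve $\beta_0$ separates the positive from the negative sides and has $O(S)$ crossings. Add it to the diagram and call the result $\DD$. Let $\DD^2$ be obtained from $\DD$ by replacing each $\alpha$--curve with two parallel copies.

Let $\lambda_f\in[-\frac12,\frac12]$ lift $a(y_f)$. For real $\tau$, give the curve of $f$ the weight $\tau\lambda_f-c$, and give $\beta_0$ the weight $c$. For the appropriate co-orientation of $\beta_0$ the terms in $c$ form a coboundary, so at $\tau=j\in\Z$ these are weights for $ja$. Choose $c$ so that they all have norm at least $S^{-3}$ for $|j|\le N$. Give the two copies of the curve of an edge $h$ weights of norm at least $\frac18$ with sum $b(h)$.

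Let $Q_s(j)$ be the form \eqref{eq:Q} on $\DD^2$. By Proposition \ref{pro:four} and Lemma \ref{lem:form}, the difference $\sign Q_s(j)-\sign Q_{s'}(j)$ equals $\pm$\eqref{eq:alt} plus a number independent of $j$. Lemma \ref{lem:small} applies to both forms.

\smallskip
\emph{Step 3: a form with few moving terms.} Give the curve of an edge $h$ in $\DD$ the weight $b(h)$ if $\|b(h)\|\ge\delta^4$, and the weight $\delta^4$ otherwise. Let $Q'_s(\tau)$ be the form \eqref{eq:Q} on $\DD$. Around each face, the signed sum of the three edge weights has norm at most $6\delta^4$. For each good face, make this sum zero by changing the weight of its selected edge at that one crossing. Call the resulting form $\widetilde Q_s(\tau)$. At the integers $|j|\le N$ it differs from $Q'_s(j)$ by at most $\delta^2S^{O(1)}\le\delta$ in norm.

The coefficient of $\cot\pi(\tau\lambda_f-c)$ in $\widetilde Q_s(\tau)$ is, up to sign, the form \eqref{eq:tri} evaluated on the jumps of a section across the three arcs of the curve of $f$. So it has rank at most one if $f$ is good, and at most two in any case. Null faces have $\lambda_f=0$. Therefore
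$$\widetilde Q_s(\tau)=Q_0+\sum_k\varepsilon_k\cot\pi(\tau\lambda_k-c)\,|\ell_k|^2 ,$$
where there are $O(S)$ terms, $Q_0$ and the linear forms $\ell_k$ have norm $\exp O(K^2)$, and the signs $\varepsilon_k$ and frequencies $\lambda_k\ne0$ are the same for $s$ and $s'$. Moreover,
\begin{equation}\label{eq:type}
\lambda:=\sum_k|\lambda_k|\le\sum_f\|a(y_f)\|+O(K^3\log K).
\end{equation}

Choose $\epsilon\in[\delta,2\delta]$ at distance at least $\delta S^{-2}$ from every eigenvalue of $\widetilde Q_s(j)$ and $\widetilde Q_{s'}(j)$ for $|j|\le N$. Put
$$G(\tau)=\sign(\widetilde Q_s(\tau)-\epsilon)-\sign(\widetilde Q_{s'}(\tau)-\epsilon).$$

We compare $G(j)$ with the signatures in Step 2. In $\DD^2$, change the second weight of each parallel pair by at most $2\delta^4$, so that the sum is the weight used in $\DD$. The crossings on such a pair contribute the left side of \eqref{eq:merge} tensored with $R_\alpha$, where $R_\alpha$ is the sum of the forms $C_{\theta_\beta}$ along the curve. The form $R_\alpha$ does not depend on $s$, since $\alpha$ bounds a disc. By \eqref{eq:merge}, a change of the variables belonging to the regions between parallel curves splits the perturbed form as the direct sum of $Q'_s(j)$ and real multiples of the $R_\alpha$.

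It follows that $\sign(\widetilde Q_s(j)-\epsilon)$ equals $\sign(Q_s(j)+E)$ plus a term independent of $s$. Here $E$ is the sum of the perturbation just made and the form $\widetilde Q_s(j)-Q_s'(j)-\epsilon$ on the regions of $\DD$, so $\|E\|\le4\delta$. By \eqref{eq:I}, the two sections belonging to a ball between parallel discs lie in the radical of $R_\alpha$. They therefore lie in the radicals of both $Q_s(j)$ and $E$, and they span all but six dimensions of $\ker Q_s(j)$. So Lemma \ref{lem:small} shows that adding $E$ changes the signature by $O(K^2\log K)$. With Step 2, this gives
\begin{equation}\label{eq:jump}
|G(j)-G(j-1)|\ge4A-O(K^3)\qquad(-N<j\le N).
\end{equation}

\smallskip
\emph{Step 4: Jensen's formula.} The function
$$F_s(\tau)=\det(\widetilde Q_s(\tau)-\epsilon)\prod_k\sin\pi(\tau\lambda_k-c)$$
is entire. Up to sign, it is the determinant of $Q_0-\epsilon$ bordered by columns $\ell_k^*$, rows $\cos\pi(\tau\lambda_k-c)\,\ell_k$ and diagonal entries $-\varepsilon_k\sin\pi(\tau\lambda_k-c)$. Put $F=F_sF_{s'}$. Hadamard's inequality and the choices of $\epsilon$ and $c$ give
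$$\log|F(\tau)|\le2\pi\lambda|\operatorname{Im}\tau|+O(SK^2),\qquad\log|F(0)|\ge-O(SK^2).$$

At any real point $\tau_0$, the jump of $G$ is at most twice the order of vanishing of $F$. To see this, remove from $\widetilde Q_s-\epsilon$ the terms with a pole at $\tau_0$, and border it instead by the corresponding $\ell_k$, with diagonal entries $-\varepsilon_k\tan\pi(\tau\lambda_k-c)$. The result is Hermitian and analytic near $\tau_0$, and its determinant is $F_s$ times a non-vanishing function. So its signature jumps by at most twice the order of $F_s$. This signature differs from that of $\widetilde Q_s-\epsilon$ by the signs of the new diagonal entries, which cancel in $G$.

By \eqref{eq:jump}, $F$ has at least $2A-O(K^3)$ zeros in each of the $2N$ unit intervals of $[-N,N]$. Jensen's formula on the disc of radius $N$ yields
$$\big(2A-O(K^3)\big)\cdot2\sum_{j=1}^N\log\frac Nj\ \le\ 4\lambda N+O(SK^2).$$
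The sum is $N-O(\log N)$. Since $A\le S\le K^4$ and $N=K^3$, we obtain $A\le\lambda+O(K^3)$. Together with \eqref{eq:type}, this proves \eqref{eq:goal}.
\end{proof}

\section{Prism manifolds}

\begin{proof}[Proof of Corollary \ref{cor:prism}]
In the notation of \cite{MP}, we have $P=(S^2,(2,1),(2,1),(m,m'),t)$ with $0<m'<m$ and $t\ge-1$, where $t+1+m'/m$ is $k/l$ or $l/k$. The upper bound for Seifert manifolds in \cite[\S1]{MP} is $t+2$ plus the sum of the partial quotients of $m/m'$. This equals $S+1$.

The double cover of the twisted $I$--bundle by $T^2\times I$ extends to a double cover $\widetilde P$ of $P$. It is the lens space whose meridians have slopes $k/l$ and $-k/l$. Reading off the Farey triangles between these slopes gives its continued fraction
$$[n_r,\dots,n_2,2n_1,n_2,\dots,n_r],$$
with sum $2S$. By \cite[Propositions 1 and 2]{JRT2}, we have $c(\widetilde P)\le2c(P)-3$, and equality would force $\widetilde P$ to be $S^3$ or some $L(2j,1)$. As $r\ge2$, the inequality is strict. Theorem \ref{thm:asym} now gives the lower bound. If $n_2,\dots,n_{r-1}$ are even, then Theorem \ref{thm:exact} gives $c(\widetilde P)=2S-3$, and so $c(P)>S$.
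\end{proof}

\end{document}
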